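# A Spectral Gap Theorem Without Algebraic Entries

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove the spectral gap property for every finitely generated group of motions of $\mathbb R^d$ ($d\ge3$) that contains a nonzero translation and whose rotations are dense in $SO(d)$. No arithmetic or Diophantine condition is imposed, and at high frequencies the gap does not depend on the rotations. On compact simple Lie groups, $SU(d)$ included, the same method gives the gap for a class of measures that contains measures of dimension zero.

## §0. Introduction and Outline

Let $g_j(x)=\theta_jx+v_j$ $(1\le j\le k)$ be orientation preserving isometries of $\mathbb R^d$. Consider the averaging operator
$$zf=\sum_{j=1}^k\big(f\circ g_j+f\circ g_j^{-1}\big)$$
on $L^2(\mathbb R^d)$. The Fourier transform splits the action into representations on the spheres $|\xi|=r$, given by
$$\rho_r(g_j)\varphi(\xi)=e(-\langle\xi,v_j\rangle)\,\varphi(\theta_j^{-1}\xi),\qquad e(t)=e^{2\pi it}.\tag{0.1}$$
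Slowly varying functions are almost invariant under any finite set of motions. Accordingly, we say that $z$ has a *spectral gap* if, for some $c>0$ and all $f$,
$$\langle(2k-z)f,f\rangle=\sum_j\|f\circ g_j-f\|_2^2\ \ge\ c\int\min(|\xi|^2,1)\,|\hat f(\xi)|^2d\xi.\tag{0.2}$$

Lindenstrauss and Varjú [LV] proved (0.2) for motions with no common fixed point, assuming that the $\theta_j$ have a spectral gap on $SO(d)$. That assumption holds for dense subgroups with algebraic entries, by the theorems of Bourgain and Gamburd [BG1, BG2] and their extension by Benoist and de Saxcé [BS]. In this paper the entries are arbitrary.

**Theorem 1.** *Let $d\ge3$. Assume that $\theta_1,\dots,\theta_k$ generate a dense subgroup of $SO(d)$, and that $\langle g_1,\dots,g_k\rangle$ contains a nonzero translation. Then $z$ has a spectral gap.*

*Moreover, there is $\varepsilon>0$, depending only on $d$, such that if one of the $g_j$ is a nonzero translation, then*
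$$\max_j\|\rho_r(g_j)\varphi-\varphi\|\ge\varepsilon\|\varphi\|\quad\text{for all }\varphi\text{ and all }r\ge r_0(g_1,\dots,g_k).\tag{0.3}$$

The hypothesis on translations says that two different elements of the group have the same rotation part. It holds, for example, when one generator is a screw motion with nonzero pitch and angle commensurable with $\pi$.

We give two applications, one to the Banach–Ruziewicz problem and one to self-similar measures.

**Corollary 2.** *Under the hypotheses of Theorem 1, every positive linear functional on the compactly supported elements of $L^\infty(\mathbb R^d)$ that is invariant under $g_1,\dots,g_k$ is a multiple of the Lebesgue integral.*

**Corollary 3.** *Given $d\ge3$, $p>0$ and an integer $s\ge0$, there is $\lambda_0<1$ with the following property. Assume that $\theta_1=\theta_2$, that $v_1\ne v_2$, and that the $\theta_1^{-1}\theta_j$ generate a dense subgroup of $SO(d)$. Then, for every $\lambda\in(\lambda_0,1)$, the self-similar measure defined by the maps $x\mapsto\lambda\theta_jx+v_j$ and probabilities $p_j\ge p$ has a $C^s$ density.*

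The closest earlier results, in [BI] and [LV] respectively, need no translation but assume the gap on $SO(d)$. In [LV] the threshold $\lambda_0$ depends on the size of that gap. Here one threshold serves for all choices of rotations.

Next, let $G$ be a compact connected Lie group with simple Lie algebra, equipped with a bi-invariant Riemannian metric. Write $|u|$ for the distance from $u$ to $1$, and $|\pi|$ for the length of the highest weight of an irreducible representation $\pi$. The role of the translation is now played by an element close to the identity.

**Theorem 4.** *There is $\varepsilon=\varepsilon(G)>0$ with the following property. If $S$ generates a dense subgroup of $G$, there is $r_0$ such that*
$$\max_{g\in S\cup\{u\}}\|\pi(g)f-f\|\ge\varepsilon\|f\|$$
*for every irreducible $\pi$, every vector $f$, and every $u\in G$ with $r_0|\pi|^{-1}\le|u|\le\varepsilon|\pi|^{-1/2}$. (For infinite $S$, read $\sup$ for $\max$.)*

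**Theorem 5.** *Let $\mu$ be a symmetric probability measure on $G$ whose support generates a dense subgroup. Assume that there are $c,\kappa\in(0,1)$ such that, for all small $\delta$,*
$$\mu\big\{g:\ \mu(B(g,\delta))\le(1-c)\,\mu(B(g,\delta^\kappa))\big\}\ge c.\tag{0.4}$$
*Then convolution by $\mu$ has a spectral gap: its spectrum on $L^2_0(G)$ is bounded away from $1$.*

Condition (0.4) holds whenever $\mu$ has positive lower local dimension on a set of positive measure. It also allows far thinner measures. Take any symmetric, finitely supported measure generating a dense subgroup, and average it with the law of $\exp\big(\sum_j\pm2^{-2^j}X\big)$, where $X\neq0$ is small and the signs are independent and unbiased. The result satisfies (0.4), although $O(\log\frac1\delta)$ balls of radius $\delta$ cover its support.

We do not settle the conjecture that every finitely generated dense subgroup of $G$ has a spectral gap. It is open even for almost every pair in $SU(2)$ (see [GJS], [PS]). For arbitrary generators, Varjú [V] proved a gap of order $(\log|\pi|)^{-A}$. We also do not treat groups of motions without translations.

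In [BG1, BG2, BS], algebraicity keeps words of length $\ell$ at distance $e^{-C\ell}$ from one another, and a product theorem then spreads the random walk. Neither step appears below. As in the proofs of relative property (T) in [Bu], [Sh], [K] and [CT], we study almost invariant measures on the dual of an abelian group; see [P] for uniformity questions in that setting. Relative property (T) itself fails for our groups, because of the low frequencies. The argument has three steps.

(a) We construct a polynomial $Q$ in the traces of generic matrices, with integer coefficients, which is small on all unitary representations. It comes from Thom's almost laws [T]. Their use against the compact places follows the proof by Chen, Hurtado and Lee [CHL] of Breuillard's height gap theorem [Br].

(b) We show that if a random character is close to trivial and has almost invariant law, then with probability at least $\frac12$ its multiples by $Q^j$ tend to zero exponentially. The point is that no loss accumulates with $j$. Were this false, a limiting argument would give an invariant measure on a space of seminorms. From that measure we would obtain an absolute value at which the group is bounded and $Q$ is not small, contrary to (a).

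(c) For real rotations, multiplication by $Q$ lowers the frequency. We can thus descend from any high frequency to a bounded one, where the contradiction is immediate.

Part 1 (§1–§5) carries out (a) and (b) for generic matrices, and its outcome is Proposition 7. Part II contains step (c) in §6, the results on motions in §7 and §8, and those on compact groups in §9 and §10. Step (b) uses compactness, so we give no numerical values for the constants.

# Part 1: Characters of the Trace Algebra

## §1. Basic Notation

Fix $d\ge2$ and put $n=d^2$, $N=2n-1$. The constructions of Part 1 depend only on $d$.

Let $\mathcal O$ be the integral domain of polynomial functions with integer coefficients on $SL_d(\mathbb C)^N$. Let $h_1,\dots,h_N\in SL_d(\mathcal O)$ be the generic matrices and $\Gamma$ the group they generate. We write $\mathbb Z\Gamma$ for the additive span of $\Gamma$ in $\mathrm{Mat}_d(\mathcal O)$.

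For a matrix $x$, let $L(x)$ denote left multiplication by $x$ on $\mathrm{Mat}_d$, and put
$$\tau(x)=\mathrm{Tr}\,L(x)=d\,\mathrm{Tr}\,x.$$
By a *characteristic coefficient* we mean a coefficient of $\det(1+tL(\gamma))$ with $\gamma\in\Gamma$. In particular $\tau(\gamma)$ is one.

**Lemma 1.1.** *There is a ring $R=\mathbb Z[t_1,\dots,t_m]\subset\mathcal O$, where $t_1=2$ and the other $t_i$ are characteristic coefficients, with the following properties. The algebra $\Lambda=R\Gamma$ is generated as an $R$-module by finitely many elements $a_1=1,a_2,\dots,a_l$ of $\Gamma$, and $\tau(\Lambda)\subset R$.*

**Proof.** The ring $\mathbb Z\Gamma$ is finitely generated and satisfies the standard polynomial identity of degree $2d$. By Shirshov's height theorem (see [KR]), there is $M$ such that it is spanned by the products $\gamma_1^{j_1}\cdots\gamma_M^{j_M}$, where $j_i\ge0$ and the $\gamma_i$ are words of length at most $M$ in $h_1^{\pm1},\dots,h_N^{\pm1}$.

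Let $R_0$ be generated by the characteristic coefficients of these finitely many words. By Cayley–Hamilton, $R_0\Gamma$ is spanned over $R_0$ by the products with all $j_i<n$. Call these products $a_i$, and adjoin the $\tau(a_i)$ to $R_0$. ∎

In the applications we control a character only on $\mathbb Z\Gamma$. The passage to $\Lambda$ uses Razmyslov's observation that Capelli polynomials absorb traces (see [KR]).

**Lemma 1.2.** *There is a finite set $\mathcal C\subset\mathbb Z\Gamma$ such that*

(1.3) *$\Lambda c\subset\mathbb Z\Gamma$ for every $c\in\mathcal C$;*

(1.4) *if the first $n$ entries of $h\in SL_d(\mathbb R)^N$ are linearly independent, then the values $c(h)$, $c\in\mathcal C$, span $\mathrm{Mat}_d(\mathbb R)$.*

**Proof.** Put
$$\mathrm{Cap}(x;y)=\sum_{\sigma\in S_n}\mathrm{sgn}(\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(n)}y_n.$$
Let $\mathcal C$ consist of its values with all arguments in $\{h_1,\dots,h_n\}$. Let $J\subset\mathbb Z\Gamma$ be the additive span of its values with all arguments in $\Gamma$. Clearly $\Gamma J\subset J$.

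Since $\mathrm{Cap}$ is alternating and multilinear in $n$ elements of a free module of rank $n$,
$$\mathrm{Cap}\big((1+t\gamma)x_1,\dots,(1+t\gamma)x_n;y\big)=\det(1+tL(\gamma))\,\mathrm{Cap}(x;y).$$
Comparing powers of $t$ gives $RJ\subset J$, and (1.3) follows.

In (1.4), multilinearity shows that the span contains every value of $\mathrm{Cap}$ on real matrices. It is therefore a two-sided ideal. To see that it is nonzero, let $x_k=e_{i_kj_k}$ run through the matrix units, and take $y_0=e_{1i_1}$, $y_k=e_{j_ki_{k+1}}$ for $1\le k<n$, and $y_n=e_{j_n1}$. Only the identity permutation contributes, and the value is $e_{11}$. ∎

## §2. The Polynomial $Q$

Throughout, $I$ denotes an $n$-element subset of $\{1,\dots,N\}$. Put
$$\Delta_I=\det\big(\tau(h_ih_k)\big)_{i,k\in I}\in R\setminus\{0\}.$$
Over the fraction field of $\mathcal O$, the family $(h_i)_{i\in I}$ is a basis of $\mathrm{Mat}_d$. Let $(h_i^\dagger)_{i\in I}$ be the dual basis for the form $\tau(xy)$. By Cramer's rule, $\Delta_Ih_i^\dagger\in\Lambda$.

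For $x\in\Lambda$ and $k\in I$, define $c^I_k(x)=\Delta_I^2\,\tau(xh_k^\dagger)\in R$. Then
$$\Delta_I^2\,x=\sum_{k\in I}c^I_k(x)\,h_k.\tag{2.1}$$

We also have $\tau(x)\cdot1=d^2\sum_{i\in I}h_ixh_i^\dagger$. Indeed, the right side is independent of the basis, and the formula is clear for matrix units. Applying it to $xh_k^\dagger$, we obtain elements $b_{ik}\in\Lambda$, independent of $x$, with
$$c^I_k(x)\cdot1=\sum_{i\in I}h_i\,x\,b_{ik}.\tag{2.2}$$

By Thom's theorem [T], for every $\delta>0$ there is a nontrivial word $W$ in two letters such that $\|W(a,b)-1\|\le\delta$ for all $a,b\in U(n)$. Fix such a word, with $\delta$ satisfying $n\delta\,(n!\,n^n)^{\binom Nn}<2^{-n}$, and define
$$Q=\big(n-\tau(W(h_1,h_2))\big)\prod_I\Delta_I\ \in R.\tag{2.3}$$
Our choice of $\delta$ ensures the following.

(2.4) *If a homomorphism $R\to\mathbb C$ turns $\tau|_\Gamma$ into the character of an $n$-dimensional unitary representation, then it sends $Q$ to a number of modulus less than $2^{-n}$.*

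**Lemma 2.5.** *There is no multiplicative function $v:R\to[0,\infty)$, with $v(0)=0$, $v(1)=1$ and $v(s+s')\le2\max(v(s),v(s'))$, that has all three of the following properties.*

(2.6) *$v(Q)\ge\frac12$.*

(2.7) *$\max_iv(t_i)\ge2$.*

(2.8) *For every $\gamma\in\Gamma$ there are a set $I$ and a sign $\pm$ such that, for all $k,i\in I$,*
$$\limsup_{j\to\infty}v\big(c^I_k(\gamma^{\pm j}h_i)\big)^{1/j}\le1.$$

**Proof.** The kernel of $v$ is a prime ideal. Let $K$ be the fraction field of the quotient. By Artin's lemma, a multiplicative function with $v(s+s')\le2\max(v(s),v(s'))$ satisfies the triangle inequality. So $v$ is an absolute value on $K$, and we extend it to $\overline K$.

By (2.6), the map $R\to K$ extends to $R[1/Q]$. By (2.1), the matrix of $L(\gamma)$ in the basis $(h_i)_{i\in I}$ has entries $\Delta_I^{-2}c_k^I(\gamma h_i)\in R[1/Q]$. We thus get representations $L_I:\Gamma\to SL_n(K)$, whose characteristic polynomials do not depend on $I$.

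By (2.8), either $L_I(\gamma)$ or its inverse has all its eigenvalues of absolute value at most $1$. The determinant is $1$. Hence all eigenvalues of all the $L_I(\gamma)$ have absolute value $1$.

If $v$ is non-Archimedean, this gives $v(t_i)\le1$ for all $i$, contrary to (2.7).

Otherwise, by Ostrowski's theorem, we may take $K\subset\mathbb C$ and $v=|\cdot|^\vartheta$ with $\vartheta>0$. Then $|t_i|\le2^n$, so (2.7) forces $n\vartheta\ge1$. Also $|\tau(\gamma)|\le n$ on $\Gamma$. The entries of $L_I(\gamma)$ are fixed linear combinations of the numbers $\tau(\gamma h_ih_k)$, so the group $L_I(\Gamma)$ is bounded. It therefore preserves a positive definite Hermitian form. Now (2.4) gives $v(Q)<2^{-n\vartheta}\le\frac12$, contrary to (2.6). ∎

## §3. The Space of Seminorms

Let $\widehat\Lambda=\mathrm{Hom}(\Lambda,\mathbb R/\mathbb Z)$, and let $\|t\|_{\mathbb T}$ be the distance from $t$ to $\mathbb Z$. The ring $\Lambda$ acts on $\widehat\Lambda$ on the right by $(\chi x)(y)=\chi(xy)$. Define
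$$|\chi|=\max_{\alpha,i}\ 2^{-|\alpha|}\,\|\chi(t^\alpha a_i)\|_{\mathbb T},\tag{3.1}$$
where $t^\alpha$ runs over the monomials in $t_1,\dots,t_m$ and $|\alpha|$ is the degree. This function is continuous and subadditive, and it vanishes only at $\chi=0$.

Each $xa_i$ is an integer combination of the elements $t^\beta a_k$. Hence there are constants $C_x\ge1$ such that
$$|\chi x|\le C_x|\chi|\qquad(x\in\Lambda).\tag{3.2}$$
Moreover,
$$\max_i|\chi t_i|=2|\chi|\qquad\text{whenever }|\chi|\le\tfrac14.\tag{3.3}$$
The inequality $\le$ is clear. If the maximum in (3.1) is attained at some $\alpha\ne0$, equality holds for any $i$ with $\alpha_i>0$. If it is attained at $\alpha=0$, equality holds for $t_1=2$.

Let $\mathcal X$ be the set of functions $p:\Lambda\to[0,\infty)$ satisfying
$$p(0)=0,\quad p(1)=1,\quad p(x\pm y)\le p(x)+p(y),\quad p(xy)\le C_y\,p(x).\tag{3.4}$$
It is compact and metrizable for pointwise convergence. Let $\mathcal Y\subset\mathcal X$ be the closed subset on which
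$$\max_ip(xt_i)=2p(x)\qquad\text{for all }x\in\Lambda.\tag{3.5}$$
Every $\chi\ne0$ defines a point $p_\chi\in\mathcal X$, by $p_\chi(x)=|\chi x|/|\chi|$.

On the open set $\{p(x)>0\}$, define the continuous map
$$(T_xp)(y)=p(xy)/p(x).$$
These maps preserve $\mathcal X$ and $\mathcal Y$. They satisfy $T_yT_x=T_{xy}$ and $T_xp_\chi=p_{\chi x}$. For $\gamma\in\Gamma$ the function $\log p(\gamma)$ is bounded and $T_\gamma$ is a homeomorphism. Since $R$ is central,
$$p(xs)\le C_x\,p(s)\quad\text{and}\quad p(sx)\le C_s\,p(x)\qquad(x\in\Lambda,\ s\in R).\tag{3.6}$$

Finally, $\log p(x^j)$ is the $j$-th Birkhoff sum of $\log p(x)$ under $T_x$. We use the ergodic theorem for functions that are bounded above, allowing the value $-\infty$.

## §4. Construction of an Absolute Value

**Proposition 6.** *There is no probability measure $m$ on $\mathcal Y$ which satisfies*
$$\int\log p(Q)\,dm(p)\ge-\log2\tag{4.1}$$
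*and is invariant under $T_Q$ and under all $T_\gamma$, $\gamma\in\Gamma$.*

Note that (4.1) makes $T_Q$ defined and continuous $m$-almost everywhere.

**Proof.** Suppose that such measures exist. We first make one of them invariant under the scalars. Its growth exponents will then contradict Lemma 2.5.

**(i) A maximizing measure.** The integral in (4.1) is affine and upper semicontinuous in $m$. Invariance under $T_Q$ passes to weak limits satisfying (4.1), by almost everywhere continuity. So the measures in question form a compact convex set. Let $\mathcal M$ be its nonempty compact convex subset on which the integral is maximal.

Let $m\in\mathcal M$, and let $B$ be invariant modulo null sets under $\Gamma$ and $T_Q$, with $0<m(B)<1$. Neither $m(\cdot\mid B)$ nor $m(\cdot\mid B^c)$ can have a larger integral than $m$. Hence

(4.2) *both of these conditional measures belong to $\mathcal M$.*

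**(ii) The kernel.** For $m\in\mathcal M$, the set
$$\mathfrak a(m)=\{s\in R:\ p(s)=0\text{ for }m\text{-a.e. }p\}$$
is an ideal that does not contain $Q$. As $R$ is Noetherian, we may choose a maximal member $\mathfrak p$ of this family of ideals. The set $\mathcal M'=\{m\in\mathcal M:\mathfrak a(m)\supset\mathfrak p\}$ is nonempty, compact and convex. We claim that
$$p(s)>0\quad m\text{-a.e.}\qquad(m\in\mathcal M',\ s\in R\setminus\mathfrak p).\tag{4.3}$$

By (3.6), the maps $T_\gamma$ and $T_Q$ send $\{p(s)=0\}$ into itself. This set is therefore invariant modulo null sets. If it had positive measure, conditioning on it would give, by (4.2), a member of $\mathcal M$ whose ideal contains both $\mathfrak p$ and $s$. This proves (4.3).

**(iii) Invariance under the scalars.** Let $s\in R\setminus\mathfrak p$ and $m\in\mathcal M'$. By (4.3), $T_sm$ is a probability measure on $\mathcal Y$. Since $s$ is central, $T_sm$ is invariant under $\Gamma$ and $T_Q$. Its points almost surely vanish on $\mathfrak p$.

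Put $\phi(p)=\log p(s)$, which is finite almost everywhere. Then
$$\log(T_sp)(Q^j)=\log p(Q^j)+\phi(T_Q^jp)-\phi(p).$$
After division by $j$, the last two terms tend to $0$ in measure. By the ergodic theorem, $T_sm$ and $m$ have the same integral (4.1). Thus $T_sm\in\mathcal M'$.

The maps $m\mapsto T_sm$ on $\mathcal M'$ are affine and commute, and they are continuous by (4.3). By the Markov–Kakutani theorem they have a common fixed point. From now on, $m$ is an extreme point of the set of common fixed points. By (4.2), every set that is invariant under $\Gamma$ and all $T_s$ ($s\notin\mathfrak p$) has measure $0$ or $1$.

**(iv) The exponents.** For $s\in R$ put
$$\lambda(s)=\int\log p(s)\,dm\in[-\infty,\infty).$$
Invariance gives $\lambda(ss')=\lambda(s)+\lambda(s')$.

By (3.6), the limit of $\frac1j\log p(s^j)$ does not increase when any of our measure preserving maps is applied to $p$. So it is invariant, hence almost surely constant:
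$$\tfrac1j\log p(s^j)\to\lambda(s)\quad\text{a.e.}\tag{4.4}$$

We claim that, for any $s_1,\dots,s_k\in R$,
$$\limsup_{j\to\infty}\ \tfrac1j\log\max_{|\alpha|=j}p(s^\alpha)\le\max_i\lambda(s_i)\quad\text{a.e.}\tag{4.5}$$
Fix a real number $A>\max_i\lambda(s_i)$ and an integer $\ell>k$. For large $j$, put $b=\lfloor j/\ell\rfloor$ and write $\alpha=b\alpha'+\alpha''$ with $0\le\alpha_i''<b$. Then $\ell-k\le|\alpha'|\le\ell+1$, so $\alpha'$ ranges over a finite set. By (3.4) and (4.4), for large $j$,
$$p(s^\alpha)\le C^{kb}\,p\big((s^{\alpha'})^b\big)\le C^{kb}e^{b|\alpha'|A},\qquad C=\max_iC_{s_i}.$$
Letting $j\to\infty$, then $\ell\to\infty$, and then lowering $A$ proves (4.5).

Put $v=e^\lambda$. The binomial formula and (4.5) give $v(s+s')\le2\max(v(s),v(s'))$. Property (2.6) is (4.1). By (3.5), for every $p\in\mathcal Y$ and every $j$ some monomial of degree $j$ has $p(t^\alpha)=2^j$. So (4.5) also gives (2.7).

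**(v) Verification of (2.8).** Fix $\gamma\in\Gamma$. The ergodic averages for $T_\gamma$ and $T_\gamma^{-1}$ have the same limit. Hence there is a function $E$ such that
$$\tfrac1j\log p(\gamma^{\pm j})\to\pm E(p)\quad\text{a.e.}$$
By the invariance of $m$ under $T_{h_i}$,
$$\tfrac1j\log p(h_i\gamma^{\pm j})\to\pm E(T_{h_i}p)\quad\text{a.e.}$$

Among the $N=2n-1$ numbers $E(T_{h_i}p)$, either $n$ are nonpositive or $n$ are nonnegative. So, for some $I$ and some sign, the set
$$B=\Big\{p:\ \limsup_{j\to\infty}\tfrac1j\log\max_{i\in I}p(h_i\gamma^{\pm j})\le0\Big\}$$
has positive measure. By (3.6), $B$ is invariant modulo null sets under every $T_s$ with $s\notin\mathfrak p$. The ergodic theorem on $B$, together with (4.4), gives
$$\lambda(s)=\frac1{m(B)}\int_B\log p(s)\,dm.\tag{4.6}$$
For $s\in\mathfrak p$ this is true as well, both sides being $-\infty$.

Take $s=c_k^I(\gamma^{\pm j}h_{i'})$ with $k,i'\in I$. By (2.2) and (3.4),
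$$p(s)\le C\max_{i\in I}p(h_i\gamma^{\pm j}),$$
with $C$ independent of $j$. The logarithm of the right side is $O(j)$, uniformly in $p$. Hence (4.6) and Fatou's lemma give $\limsup_j\frac1j\lambda(s)\le0$. This is (2.8), and we have contradicted Lemma 2.5. ∎

## §5. Decay Along the Powers of $Q$

We write $\|\cdot\|_{TV}$ for the total variation norm, and $\nu h_i$ for the image of $\nu$ under $\chi\mapsto\chi h_i$.

**Proposition 7.** *There is $\varepsilon_0=\varepsilon_0(d)>0$ such that the following holds. Let $\nu$ be a probability measure on $\widehat\Lambda$ satisfying*

(5.1) *$\|\nu h_i-\nu\|_{TV}\le\varepsilon_0$ for $1\le i\le N$;*

(5.2) *$\int|\chi|\,d\nu\le\varepsilon_0$.*

*Then*
$$\nu\big\{\chi:\ |\chi Q^j|\le2^{-j}\text{ for all }j\ge0\big\}\ge\tfrac12.\tag{5.3}$$

**Proof.** Suppose not. For each small $\eta>0$, take a counterexample $\nu$ with $\varepsilon_0\le\eta$ and $\varepsilon_0^\eta\le\eta^2$. Denote the $\nu$-expectation by $\mathbb E$. We will select a random time $j$ at which decay fails, in a way that is almost equivariant.

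Put
$$\sigma_j=\big(2^j|\chi Q^j|\big)^\eta,\qquad H_j=\sigma_0+\dots+\sigma_j,\qquad w_j=\sigma_je^{-H_j}.$$
Comparison with $\int_0^\infty e^{-t}dt$ gives $\sum_jw_j\le1$. By Jensen's inequality, $\mathbb E\,\sigma_0\le\eta^2$.

Let $\kappa=\eta\log\max_i(2C_Q,C_{h_i},C_{h_i^{-1}})$, so that $\kappa=O(\eta)$. By (3.2), $\sigma_{j+1}\le e^\kappa\sigma_j$. Consequently
$$w_{j+1}\le(1+2\kappa)w_j,\qquad\sigma_{j+1}\le\sigma_0+2\kappa H_j.\tag{5.4}$$

Since (5.3) fails, with probability at least $\frac14$ we have both $\sigma_0\le\frac14$ and $\sigma_j>1$ for some $j$. On this event, let $J$ be the first index with $H_J\ge1$. Then $H_J\le2$ by (5.4), and so $\sum_{j=1}^Jw_j\ge\frac34e^{-2}$. Therefore
$$Z:=\mathbb E\sum_{j\ge1}w_j\ge\tfrac1{40}.$$
Define a probability measure on $\mathcal X$ by
$$m_\eta=\frac1Z\,\mathbb E\sum_{j\ge0}w_{j+1}(\chi)\,\delta_{p_{\chi Q^j}},\tag{5.5}$$
omitting the terms of weight zero. We check that it approximately satisfies each condition in Proposition 6.

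**(i) Invariance under $\Gamma$.** Replacing $\chi$ by $\chi h_i$ multiplies each $\sigma_j$ and each $H_j$ by a factor between $e^{-\kappa}$ and $e^\kappa$. Hence
$$\sum_j|w_j(\chi h_i)-w_j(\chi)|\le2\kappa\sum_j\sigma_j(1+H_j)e^{-H_j/2}=O(\eta),$$
again by comparison with an integral. Since $T_{h_i}p_{\chi Q^j}=p_{\chi h_iQ^j}$, this estimate and (5.1) give $\|T_{h_i}m_\eta-m_\eta\|_{TV}=O(\eta)$.

**(ii) Invariance under $Q$.** The map $T_Q$ shifts the index in (5.5). Since $w_j\to0$, (5.4) gives
$$\|T_Qm_\eta-m_\eta\|_{TV}\le\frac1Z\,\mathbb E\Big[w_1+\sum_{j\ge1}|w_{j+1}-w_j|\Big]\le\frac1Z\,\mathbb E[2w_1+4\kappa]=O(\eta).$$

**(iii) The exponent of $Q$.** If $w_{j+1}>0$, then
$$\eta\log\big(2p_{\chi Q^j}(Q)\big)=\log\frac{\sigma_{j+1}}{\sigma_j}\ge1-\frac{\sigma_j}{\sigma_{j+1}}.$$
Multiplied by $w_{j+1}$, the right side becomes $w_{j+1}-\sigma_je^{-H_{j+1}}$, which is at least $w_{j+1}-w_j$. For the omitted terms, $w_{j+1}-w_j\le0$. Summing over $j$, we obtain
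$$\int\log\big(2p(Q)\big)\,dm_\eta\ge-\frac{\mathbb E\,w_0}{\eta Z}\ge-40\eta.$$

**(iv) Concentration on $\mathcal Y$.** If $\sigma_j>\frac12$, then by (5.4) either $\sigma_0>\frac14$ or $H_j\ge\frac1{8\kappa}$. The corresponding terms of (5.5) have total mass at most $40(4\eta^2+e^{-1/(8\kappa)})$.

In all other terms $|\chi Q^j|\le2^{-1/\eta}$. For fixed $x\in\Lambda$ and small $\eta$, (3.2) and (3.3) show that these terms satisfy $\max_ip(xt_i)=2p(x)$.

Let $m$ be a weak limit point of $m_\eta$ as $\eta\to0$. By (iv) it is carried by $\mathcal Y$, and by (i) it is $\Gamma$-invariant. By (iii) and upper semicontinuity it satisfies (4.1). In particular $T_Q$ is continuous $m$-almost everywhere, so (ii) gives invariance under $T_Q$. This contradicts Proposition 6. ∎

# Part II: Analysis on Motion Groups and Compact Groups

## §6. Escape from Slabs

Call a tuple $h\in SO(d)^N$ *admissible* if $Q(h)\ne0$. This is an open condition. The first $n$ entries of an admissible tuple span $\mathrm{Mat}_d(\mathbb R)$, and by (2.4) we have $0<|Q(h)|<\frac12$.

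The second half of the next proof is the escape argument of Eskin, Mozes and Oh [EMO].

**Lemma 6.1.** *Let $H\subset SO(d)$, $d\geq2$, be a closed connected subgroup acting irreducibly on $\mathbb C^d$, and let $S$ generate a dense subgroup of $H$. Then some admissible tuple consists of words in $S$ of length at most $\ell(d)$.*

**Proof.** By Burnside's theorem $H$ spans $\mathrm{Mat}_d(\mathbb R)$, so no $\Delta_I$ vanishes identically on $H^N$. The center of $H$ consists of real scalars, so $H$ is semisimple. By Borel's theorem [Bo], a nontrivial word map on a connected semisimple group is dominant. Hence $W\not\equiv1$ on $H^2$, and the first factor of (2.3) does not vanish identically either. By analyticity and density, $Q$ is nonzero somewhere on $\langle S\rangle^N$.

Let $\mathcal P$ be the space of polynomials on $\mathrm{Mat}_d(\mathbb R)^N$ of degree at most that of a fixed polynomial representing $Q$. Let $\mathcal P_\ell\subset\mathcal P$ consist of those that vanish on all tuples of words of length at most $\ell$. These spaces decrease, so $\mathcal P_\ell=\mathcal P_{\ell+1}$ for some $\ell\le\dim\mathcal P$.

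For this $\ell$, the space $\mathcal P_\ell$ is stable under translation by $(S\cup S^{-1}\cup\{1\})^N$. Its elements therefore vanish on all of $\langle S\rangle^N$, and so $Q\notin\mathcal P_\ell$. ∎

**Proposition 8.** *There is $\varepsilon_1=\varepsilon_1(d)>0$ such that, for every compact set $\Omega$ of admissible tuples, there is $r_0$ with the following property. Let $h\in\Omega$ and $u\in\mathbb R^d$. Let $\sigma$ be a probability measure on the sphere $|\xi|=r$, where $r|u|\ge r_0$. Then*
$$\max_i\|h_i\sigma-\sigma\|_{TV}+\int\|\langle\xi,u\rangle\|_{\mathbb T}\,d\sigma(\xi)>\varepsilon_1.\tag{6.2}$$

**Proof.** Rescale so that $|u|=1$, and assume that (6.2) fails. We must bound $r$ in terms of $\Omega$. For every word $\gamma$ of length $\ell$ in the $h_i$,
$$\int\|\langle\xi,\gamma u\rangle\|_{\mathbb T}\,d\sigma\le(\ell+1)\varepsilon_1.\tag{6.3}$$

By (1.4) and compactness, there is $c\in\mathcal C$ for which $u'=c(h)u$ has length bounded below in terms of $\Omega$. Define $\chi_\xi\in\widehat\Lambda$ by
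$$\chi_\xi(x)=\langle\xi,x(h)u'\rangle\bmod1,$$
and let $\nu$ be the image of $\sigma$ under $\xi\mapsto\chi_\xi$. Since $\chi_\xi h_i=\chi_{h_i^{-1}\xi}$, condition (5.1) holds if $\varepsilon_1\le\varepsilon_0$.

Choose $M$ with $2^{-M}\le\varepsilon_0/2$. By (1.3), each of the finitely many elements $t^\alpha a_ic$ with $|\alpha|<M$ is a fixed integer combination of words. So (6.3) gives
$$\int|\chi|\,d\nu\le2^{-M}+C(d)\,\varepsilon_1.$$
Thus (5.2) holds too, once $\varepsilon_1$ is small in terms of $d$.

Proposition 7 now gives a point $\xi$ with $|\xi|=r$ and $|\chi_\xi Q^j|\le2^{-j}$ for all $j$. Put $q=Q(h)$. Since $a_1=1$, (3.2) yields
$$\|q^j\langle\xi,h_iu'\rangle\|_{\mathbb T}\le C_{h_i}2^{-j}\qquad(j\ge0,\ 1\le i\le N).\tag{6.4}$$

Let $A=\max_i|\langle\xi,h_iu'\rangle|$. Since the $h_i$ span $\mathrm{Mat}_d(\mathbb R)$, we have $A\ge c(\Omega)\,r$. So it suffices to bound $A$.

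Suppose that $A\ge\frac12$, and let $j$ be least with $|q|^jA<\frac12$. Then $|q|^jA\ge|q|/2$, and (6.4) gives $2^j\le C/|q|$. As $|q|$ is bounded below on $\Omega$, this bounds $j$. It therefore bounds $A<|q|^{-j}$. ∎

## §7. Expansion in $\mathbb R^d$ (1)

**Proof of Theorem 1.** Adjoining a fixed word to the generators changes the left side of (0.2) by a bounded factor. We may therefore assume that one of the $g_j$ is the translation by a vector $u\ne0$.

Let $\varphi$ be a unit vector with $\max_j\|\rho_r(g_j)\varphi-\varphi\|<\varepsilon$, and put $\sigma=|\varphi|^2d\xi$. If $g$ is a word of length at most $\ell=\ell(d)$, with rotation part $\theta$, then
$$\|\theta\sigma-\sigma\|_{TV}\le2\|\rho_r(g)\varphi-\varphi\|\le2\ell\varepsilon.$$
Since $|e(t)-1|\ge4\|t\|_{\mathbb T}$, we also have $\int\|\langle\xi,u\rangle\|_{\mathbb T}\,d\sigma\le\varepsilon$.

For $d\ge3$ the group $SO(d)$ is irreducible on $\mathbb C^d$, so Lemma 6.1 applies. Take $\varepsilon=\varepsilon_1/(2\ell+1)$. Proposition 8 then gives $r<r_1$, for some $r_1$ depending on the $g_j$. This proves (0.3).

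It remains to treat $r\le r_1$. Put $a=\min\big(\frac{|u|}4,\frac1{4r_1}\big)$. By density and compactness, there is a finite set $\Theta\subset\langle\theta_1,\dots,\theta_k\rangle$ such that every unit vector $\omega$ has $a<\langle\omega,\theta u\rangle<2a$ for some $\theta\in\Theta$. For $|\xi|=r\le r_1$, it follows that
$$\sum_{\theta\in\Theta}|e(\langle\xi,\theta u\rangle)-1|^2\ge(4ar)^2.$$
The translations by the vectors $\theta u$ are fixed words in the $g_j$. Hence
$$\sum_j\|\rho_r(g_j)\varphi-\varphi\|^2\ge c\,r^2\|\varphi\|^2\qquad(r\le r_1).$$
Together with (0.3), integration in $r$ and Plancherel's theorem give (0.2). ∎

## §8. Expansion in $\mathbb R^d$ (2)

The passage from a gap to uniqueness of invariant means is classical (see [R]). The deduction of Corollary 3 from a norm estimate is the one used in [LV].

**Proof of Corollary 2.** The closure of the translation subgroup is a nonzero closed subgroup of $\mathbb R^d$ invariant under $SO(d)$, so it is all of $\mathbb R^d$. Hence every invariant Radon measure is a multiple of Lebesgue measure.

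Let $\Phi$ be an invariant positive functional. The Yosida–Hewitt decomposition [YH], applied on each ball, gives $\Phi=\Phi_a+\Phi_s$. Here $\Phi_a$ is integration against a locally integrable function, and on each ball $\Phi_s$ is carried by sets of arbitrarily small measure. Both parts are positive, and both are invariant by uniqueness. So $\Phi_a$ is a multiple of the Lebesgue integral.

Suppose that $\Phi_s\ne0$. On continuous functions it is then a positive multiple of the Lebesgue integral. Given $\kappa>0$, a large dilate of a radial Lipschitz bump gives $\phi\ge0$ with
$$\Phi_s(\phi)=1,\qquad\sum_j\Phi_s\big(|\phi\circ g_j^{-1}-\phi|\big)\le\kappa.$$
The mean $M(F)=\Phi_s(\phi F)$ is carried by a set $E$ of positive measure, which we may take as small as we please. It satisfies $\sum_jM(F_j\circ g_j-F_j)\le\kappa$ for all real $F_j$ with $\|F_j\|_\infty\le1$.

Some probability density $\psi$ on $E$ has $\sum_j\|\psi\circ g_j^{-1}-\psi\|_1\le2\kappa$. Otherwise the Hahn–Banach theorem would give such functions $F_j$ with $\sum_j(F_j\circ g_j-F_j)\ge2\kappa$ almost everywhere on $E$, contrary to the bound for $M$.

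Take $f=\sqrt\psi$ in (0.2). The left side is at most $2\kappa$. Since $|\hat f|^2\le|E|$, the right side is at least $c/2$ when $|E|$ is small. This is impossible for $\kappa<c/4$. ∎

**Proof of Corollary 3.** Apply (0.3) to the motions $g_1^{-1}g_j$, one of which is a nonzero translation. For $r\ge r_0$ and $\|\varphi\|=1$,
$$\Big\|\sum_jp_j\rho_r(g_j)\varphi\Big\|^2=1-\sum_{i<j}p_ip_j\|\rho_r(g_i)\varphi-\rho_r(g_j)\varphi\|^2\le1-p^2\varepsilon^2.$$
The self-similar measure $\nu$ satisfies
$$\hat\nu(\xi)=\sum_jp_j\,e(-\langle\xi,v_j\rangle)\,\hat\nu(\lambda\theta_j^{-1}\xi).$$
So the mean $A(r)$ of $|\hat\nu|^2$ over the sphere of radius $r$ obeys $A(r)\le(1-p^2\varepsilon^2)A(\lambda r)$ for $r\ge r_0$. Thus
$$A(r)=O(r^{-b}),\qquad b=\frac{\log(1-p^2\varepsilon^2)}{\log\lambda}.$$
If $b>2(s+d)$, then $|\xi|^s\hat\nu$ is integrable and $\nu$ has a $C^s$ density. This condition on $\lambda$ involves only $d$, $p$ and $s$. ∎

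## §9. Expansion in Compact Groups (1)

Let $\mathfrak g$ be the Lie algebra of $G$, and now take $d=\dim\mathfrak g$. The group $\mathrm{Ad}\,G\subset SO(\mathfrak g)$ is connected and irreducible on $\mathfrak g\otimes\mathbb C$. Call a tuple in $G^N$ admissible if its image under $\mathrm{Ad}$ is admissible.

The Fourier transform is replaced by coherent states (cf. [Si]).

**Lemma 9.1.** *Let $\pi$ be irreducible and $f$ a unit vector. There is a probability measure $\sigma$ on the sphere $|\xi|=|\pi|$ in $\mathfrak g$ such that, for all $g\in G$ and $X\in\mathfrak g$,*
$$\|\mathrm{Ad}(g)\sigma-\sigma\|_{TV}\le2\|\pi(g)f-f\|,\tag{9.2}$$
$$\int\|\langle\xi,X\rangle\|_{\mathbb T}\,d\sigma\le\|\pi(\exp X)f-f\|+C_G|\pi|^{1/2}|X|.\tag{9.3}$$

**Proof.** Let $v$ be a unit highest weight vector. Represent the highest weight by $\omega\in\mathfrak g$, with $|\omega|=|\pi|$, normalized so that
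$$d\pi(Y)v=2\pi i\langle\omega,Y\rangle v+v_Y,\qquad v_Y\perp v.$$
Let $(Y_a)$ be an orthonormal basis of $\mathfrak g$, and let $\varrho$ be half the sum of the positive roots. The Casimir eigenvalue is
$$\sum_a\|d\pi(Y_a)v\|^2=4\pi^2\big(|\omega|^2+2\langle\omega,\varrho\rangle\big).$$
Hence $\sum_a\|v_{Y_a}\|^2\le C|\omega|$.

For a vector $f'$ put $Uf'(g)=(\dim\pi)^{1/2}\langle f',\pi(g)v\rangle$. By Schur orthogonality, $U$ is an isometry into $L^2(G)$. It intertwines $\pi$ with left translation. Let $\sigma$ be the image of $|Uf|^2dg$ under $g\mapsto\mathrm{Ad}(g)\omega$. Then (9.2) follows from the Cauchy–Schwarz inequality.

Put $\Phi(g)=\langle\mathrm{Ad}(g)\omega,X\rangle$. For every vector $f'$,
$$\big(U\,d\pi(X)f'-2\pi i\,\Phi\,Uf'\big)(g)=-\sum_a\langle\mathrm{Ad}(g)^{-1}X,Y_a\rangle\,(\dim\pi)^{1/2}\langle f',\pi(g)v_{Y_a}\rangle.$$
By Cauchy–Schwarz and Schur orthogonality, the right side has $L^2$ norm at most $C|\omega|^{1/2}|X|\,\|f'\|$. Differentiating $t\mapsto e(-t\Phi)\,U\pi(\exp tX)f$ on $[0,1]$, we get
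$$\|U\pi(\exp X)f-e(\Phi)Uf\|_2\le C|\omega|^{1/2}|X|.$$
This bounds $\|(e(\Phi)-1)Uf\|_2$ by the right side of (9.3), and (9.3) follows. ∎

**Proposition 9.** *There is $\varepsilon_2=\varepsilon_2(G)>0$ such that, for every compact set $\Omega\subset G^N$ of admissible tuples, there is $r_0$ with the following property. If $h\in\Omega$ and $r_0|\pi|^{-1}\le|u|\le\varepsilon_2|\pi|^{-1/2}$, then one of $h_1,\dots,h_N,u$ moves any given unit vector of $\pi$ by more than $\varepsilon_2$.*

**Proof.** Write $u=\exp X$ with $|X|=|u|$. If the conclusion fails, the measure of Lemma 9.1 makes the left side of (6.2) at most $(3+C_G)\varepsilon_2$, with $X$ in place of $u$. For $\varepsilon_2=\varepsilon_1/(3+C_G)$ this contradicts Proposition 8. ∎

Theorem 4 follows from Proposition 9 and Lemma 6.1, with $\varepsilon=\varepsilon_2/\ell(d)$.

## §10. Expansion in Compact Groups (2)

Commutators allow the small element to be much farther from the identity.

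**Lemma 10.1.** *Let $0<\kappa<1$, and let $\Omega\subset G^N$ be a compact set of admissible tuples. There are $\varepsilon_3=\varepsilon_3(G,\kappa)>0$ and $r_1$ such that the following holds. If $h\in\Omega$, $r=|\pi|\ge r_1$ and*
$$r^{-1/4}\le|u|\le r^{-\kappa/4},$$
*then one of $h_1,\dots,h_N,u$ moves any given unit vector of $\pi$ by more than $\varepsilon_3$.*

**Proof.** For $Y\ne0$ the vectors $\mathrm{Ad}(h_i)Y$ span $\mathfrak g$, which has trivial center. By compactness,
$$\max_i\big|[X,\mathrm{Ad}(h_i)Y]\big|\ge c(\Omega)\,|X|\,|Y|.$$
The group commutator of $\exp X$ and $\exp Y$ has logarithm $[X,Y]+O\big(|X||Y|(|X|+|Y|)\big)$.

So, for large $r$, we may define $u_1=u$ and $u_{j+1}=[u_j,h_iuh_i^{-1}]$, choosing $i$ at each step so that $|u_{j+1}|$ is comparable with $|u_j||u|$. The constants depend only on $\Omega$.

Let $j$ be least with $|u|^j\le r^{-0.6}$. Then $j\le1+3/\kappa$ and $|u|^j\ge r^{-0.85}$. For large $r$, Proposition 9 therefore applies to $u_j$. This element is a word in $h_1,\dots,h_N,u$ whose length is bounded in terms of $\kappa$. ∎

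**Proof of Theorem 5.** By density, $1$ is not an eigenvalue of $\pi(\mu)$ for any nontrivial irreducible $\pi$. It therefore suffices to treat large $r=|\pi|$.

Suppose that $\langle\pi(\mu)f,f\rangle\ge1-t^2$ for a unit vector $f$ and some $t>0$. The function $D(g)=\|\pi(g)f-f\|$ is subadditive and symmetric, and $\int D\,d\mu\le2t$. We bound $t$ from below. In what follows, $C$ depends only on $G$ and $\mu$.

Let $\mu_1$ be the $\ell(d)$-fold convolution power of $\frac12(\delta_1+\mu)$. By Lemma 6.1, the support of $\mu_1^{\otimes N}$ contains an admissible tuple. Fix a compact neighborhood $\Omega$ of it that consists of admissible tuples. Then $\mu_1^{\otimes N}(\Omega)>0$, so there is $h\in\Omega$ with
$$\max_iD(h_i)\le Ct.\tag{10.2}$$

Next put $\delta=r^{-1/4}$. Choose $g$ with law $\mu$, and then choose $g'$ with law $\mu$ conditioned on $B(g,\delta^\kappa)$. The law of $g'$ has density
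$$\int_{B(g',\delta^\kappa)}\frac{d\mu(g)}{\mu(B(g,\delta^\kappa))}$$
with respect to $\mu$. The ball $B(g',\delta^\kappa)$ is covered by boundedly many sets of diameter less than $\delta^\kappa$, and each contributes at most $1$ to this integral. So the density is bounded, and $\mathbb E\,D(g^{-1}g')\le Ct$.

By (0.4), we have $\delta\le|g^{-1}g'|\le\delta^\kappa$ with probability at least $c^2$. Hence there is $u\in G$ with
$$r^{-1/4}\le|u|\le r^{-\kappa/4},\qquad D(u)\le Ct.\tag{10.3}$$
Lemma 10.1, together with (10.2) and (10.3), gives $Ct>\varepsilon_3$. This bound is independent of $\pi$, which proves the theorem. ∎
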